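\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Tight Revenue Guarantees for First-Price Auctions\\ with Monopoly Reserves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller who runs a first-price auction can protect her revenue by setting each buyer's reserve to that buyer's monopoly price. When buyers are asymmetric, the resulting equilibria rarely have a closed form, and it is hard to tell how much revenue this rule gives up. Hartline, Hoy and Taggart (2014) proved that, for independent regular values, every Bayes--Nash equilibrium is within a factor $2e/(e-1)\approx3.16$ of the optimal auction, whereas the worst known instances lose a factor $2$. We close this gap: \emph{every equilibrium earns at least half of the optimal revenue}. First, we use the monopoly reserves to merge all buyers into one fictitious buyer, whose utility at quantile $t$ receives weight $1/t$. Next, adapting the approach of Kumar and Mouchtaki (2025) to prior-independent bidding, we construct a strategy for this buyer from an ordinary differential equation that equalizes her regret across competing bids. The weights make the regret vanish, which removes the factor $e/(e-1)$. We then prove the same guarantee for pay-your-bid auctions of any number of identical units, and for generalized first-price auctions whose position weights have log-concave decrements. For every number of units, the revenue price of anarchy and price of stability both equal $2$. Our results need only single-peaked revenue curves, and allow overbidding and arbitrary tie-breaking.
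\end{abstract}

\section{Introduction}\label{sec:intro}

The revenue-optimal auction of \citet{myerson1981} ranks buyers by their virtual values, so it depends on the whole value distribution of every participant. A much simpler design ranks buyers by their bids and uses the distributions only to set reserves. The natural reserve for a buyer is her \emph{monopoly price}, the price that the seller would post if she were the only customer. It is one number per buyer, and it need not be revised when competitors come and go. For second-price auctions, the cost of this simplicity is known exactly: with regular values, monopoly reserves secure half of the optimal revenue, and no more in the worst case \citep{hr2009}.

For first-price auctions, the same question has remained open. Asymmetric buyers shade their bids by different amounts, so a buyer may lose to a bid far below her value, and revenue can be either higher or lower than under the second-price rule \citep{mr2000}. The central result of \citet{hht2014} is that monopoly reserves nevertheless secure a fraction $(e-1)/(2e)\approx31.6\%$ of the optimal revenue in every equilibrium. The hard instance for second-price auctions shows that no guarantee above $50\%$ is possible. After determining the exact welfare guarantee of the first-price auction, \citet{jl2023} asked for its exact revenue guarantees in the presence of reserves. We answer this question for monopoly reserves. The worst case is $50\%$, the same as for the second-price auction.

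\subsection{Main Contributions}

We consider unit-demand buyers with independent private values, and compare the revenue of an arbitrary Bayes--Nash equilibrium with that of the optimal auction. We never solve for the equilibrium. Instead, we use two expressions for its revenue: the expected sum of the winning bids, and the expected sum of the winners' virtual values. We prove that these two quantities add up to at least the optimal revenue.

\textbf{Revenue evaluation.} Our starting point is a lower bound on each buyer's probability of winning. A buyer who can secure a high utility must win often, and all the more so if each win costs her a substantial reserve. Monopoly reserves are always substantial: the reserve is at least $1-t$ times the virtual value at quantile $t$. In Theorem~\ref{thm:evaluation}, we turn this fact into a bound on revenue in which the utility available at quantile $t$ is multiplied by $1/t$.

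\textbf{Tight guarantee for a single item.} The factor $e/(e-1)$ in the earlier bound arises from protecting each value separately against the worst competing bid. A buyer with a fixed value must then accept a regret of $1/e$ times that value. \citet{km2025} show how to do better when the value is random: assign a bid to each quantile, and choose the assignment through an ordinary differential equation (ODE) that equalizes regret across competing bids. Their theorem does not improve the revenue bound by itself, because their minimax regret returns to $1/e$ when the value is deterministic. Their method does, once it is combined with the weights $1/t$. These weights allow us to merge all buyers into one whose value is the largest virtual value. The equalizing ODE for this buyer is linear, and its solution has arbitrarily small regret. This proves that every equilibrium earns half of the optimal revenue (Theorem~\ref{thm:single}).

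\textbf{Multiple units and positions.} With several units, revenue is no longer determined by one winning bid, and the buyers can no longer be merged. We replace the merging step by a comparison with a market that has a Poisson number of buyers. The comparison moves continuously between the two markets while holding fixed the probability that a unit is left over. It gives the factor $2$ for every number of units, and for a class of position auctions that includes geometric and linear weights (Theorem~\ref{thm:multi}). The bound of \citet{hht2014} is $2e/(e-1)$ in these settings as well.

\subsection{Related Work}

The closest work is that of \citet{hht2014}, which builds on the smoothness framework of \citet{st2013}; see \citet{hartline2026} for a recent survey. We follow their plan of covering the optimal revenue by equilibrium virtual surplus and equilibrium bids, a plan that goes back to \citet{hr2009}. Our contribution is to carry it out with no loss. The matching instance is an atomless, multi-unit version of the example used in those two papers, and we include it for completeness. To our knowledge, the bound $2e/(e-1)$ has not been improved before.

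The single-item construction follows \citet{km2025}. From their work we take the reduction to deterministic competing bids, the use of quantile-based strategies, and the equalizing ODE. They study one buyer who faces unknown competition, and do not consider equilibria or revenue. When the value is deterministic, their problem becomes the pricing problem of \citet{bs2008}, whose minimax regret is $1/e$.

For welfare, the guarantee $1-1/e$ of \citet{st2013} was improved by \citet{htw2018}, and \citet{jl2022} established the tight value $1-1/e^2$. Like \citet{htw2018}, we count the contribution of every buyer, and not only that of the optimal winner. Populations of many small buyers, which underlie our Poisson comparison, appear in \citet{jl2022} as pseudo bidders. \citet{hsv2026} study the welfare of multi-unit first-price auctions with large supply. \citet{bbm2017} and \citet{zhang2026} give revenue guarantees of a different kind, which are robust to the information structure or to the solution concept.

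Other ways of setting reserves have their own guarantees. A first-price auction can imitate posted prices. For a single item and regular values, a suitable anonymous reserve therefore gives a factor of about $2.62$ \citep{ahnpy2019,jlqtx2019}, and jointly chosen personalized reserves give $e/(e-1)$ \citep{chms2010,yan2011}. In both cases a buyer's reserve depends on the distributions of her competitors, and neither result applies to monopoly reserves. Finally, comparisons between Bernoulli sums and their more dispersed relatives date to \citet{hoeffding1956}. One step of ours is a form of the negative-correlation, or Rayleigh, property of uniform matroids \citep{cw2006}.

\section{Model}\label{sec:model}

\paragraph{Notation.} We write $x^+=\max\{x,0\}$ and adopt the convention $0\cdot\infty=0$. The $j$-th largest entry of $a\in\mathbb{R}_+^n$ is $a_{(j)}$, with $a_{(j)}=0$ for $j>n$. The quantile function of a cumulative distribution function (CDF) $D$ on $[0,\infty)$ is $D^-(t)=\inf\{w\ge0: D(w)\ge t\}$, for $t\in(0,1)$. It satisfies $D^-(t)>w$ if and only if $t>D(w)$. An integer-valued random variable is \emph{log-concave} if its support is an interval of integers and its probabilities satisfy $z_l^2\ge z_{l-1}z_{l+1}$ for all $l$. Such a variable has a finite mean.

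There are $n$ risk-neutral buyers, each of whom wants one unit. Their values $v_i\sim F_i$ are independent. Each $F_i$ has a finite mean, and a density $f_i$ that is positive on the interior of an interval in $[0,\infty)$ and zero outside that interval. The \emph{monopoly reserve} $r_i>0$ is any maximizer of the revenue curve $p\mapsto p(1-F_i(p))$. We assume that this curve is \emph{single-peaked}: non-decreasing below $r_i$ and non-increasing above it. On the support, its derivative is $-\varphi_if_i$ almost everywhere, where
\[
\varphi_i(v)=v-\frac{1-F_i(v)}{f_i(v)}
\]
is the virtual value. The assumption thus says that $\varphi_i\le0$ below $r_i$ and $\varphi_i\ge0$ above it, almost everywhere. It holds in particular when $F_i$ is \emph{regular}, that is, when $\varphi_i$ is non-decreasing. Let $\psi_i=\varphi_i(v_i)^+$, and let $D_i$ be its CDF. Then, almost surely,
\begin{equation}\label{eq:psi}
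0\le\psi_i\le v_i,\qquad \psi_i=0\ \text{ if } v_i\le r_i,\qquad\text{and}\qquad \E[\psi_i]=r_i(1-F_i(r_i))\le r_i.
\end{equation}

The seller has $K\ge1$ identical units. Each buyer either submits a bid $b_i\ge r_i$ or abstains, which we record as $b_i=0$. The $K$ highest submitted bids win, or all of them if there are fewer than $K$, and each winner pays her bid. Ties are broken by an arbitrary, possibly random, rule that depends on the bids. We allow $K$ to be a log-concave random variable, drawn independently after the bids are ranked. The case $K\equiv1$ is the usual first-price auction, and $K\equiv k$ is the $k$-unit pay-your-bid auction. A random $K$ is equivalent to the generalized first-price auction in which the $j$-th highest bidder receives a position of weight $\alpha_j=\Prob(K\ge j)$ and pays $\alpha_j$ times her bid. Examples are $\alpha_j=\theta^{j-1}$ with $\theta\in(0,1)$, and $\alpha_j=(1-(j-1)/m)^+$ with $m$ a positive integer.

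A strategy maps each value to a distribution of bids, measurably, and buyers randomize independently. Given a profile of strategies, let $a_i(b)$ be the probability that buyer $i$ wins with the bid $b$, so that $a_i(0)=0$. The profile is a Bayes--Nash \emph{equilibrium} if, for every $i$ and almost surely, $b_i$ maximizes $(v_i-b)\,a_i(b)$ over $b\in\{0\}\cup[r_i,\infty)$.

\medskip
\noindent\textbf{Objective.} The revenue of an equilibrium is
\begin{equation}\label{eq:rev}
\Rev=\E\Big[\sum_{j\le K}b_{(j)}\Big]=\int_0^\infty\E\big[\min\{K,\#\{i:b_i>b\}\}\big]\,db.
\end{equation}
Let $\OPT$ be the supremum of the revenue over all Bayesian incentive compatible and interim individually rational mechanisms. By \citet{myerson1981}, the revenue of such a mechanism is at most the expected sum of its winners' virtual values. Hence
\begin{equation}\label{eq:opt}
\OPT\le\E\Big[\sum_{j\le K}\psi_{(j)}\Big]=\int_0^\infty\E\big[\min\{K,\#\{i:\psi_i>w\}\}\big]\,dw.
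\end{equation}
For a given supply, the \emph{revenue price of anarchy} is the supremum of $\OPT/\Rev$ over all $n$, all value distributions as above, and all equilibria. The \emph{revenue price of stability} is defined in the same way, except that each instance is credited with the supremum of its equilibrium revenues. Both range over instances that have an equilibrium. We do not require equilibria to be pure or unique, or buyers to bid below their values.

\section{Revenue Evaluation}\label{sec:evaluation}

Fix an equilibrium. We summarize the competition in it by the functions
\[
H(b)=\Prob\big(\#\{j:b_j>b\}<K\big)\quad\text{and}\quad H_i(b)=\Prob\big(\#\{j\ne i:b_j>b\}<K\big),\qquad b\ge0.
\]
Thus $H$ is the CDF of the $K$-th highest bid, and $H_i\ge H$ is the same CDF with buyer $i$ removed. Our first result bounds revenue from below in terms of these functions. The quantity $X_i(t)$ in the statement is a lower bound on the probability that buyer $i$ wins when her virtual value is positive and lies at quantile $t$.

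\begin{theorem}\label{thm:evaluation}
For every equilibrium, there are non-decreasing functions $X_i:(0,1)\to[0,1]$ such that
\begin{equation}\label{eq:evaluation}
\Rev\ \ge\ \sum_{i=1}^n\int_0^1D_i^-(t)\,X_i(t)\,dt,
\end{equation}
and the following hold for every buyer $i$, every $t\in(0,1)$ and every $b\ge0$:
\begin{enumerate}
\item Above the reserve: if $b\ge r_i$, then $D_i^-(t)X_i(t)\ge(D_i^-(t)-b)H(b)/t$.
\item Below the reserve: if $b<r_i$, then $X_i(t)\ge H_i(b)$.
\item Participation: if $b<r_i$ and $H(b)>0$, then $\Prob(b_i\le b)\le D_i(0)$.
\end{enumerate}
\end{theorem}

The factor $1/t$ in part 1 is what the rest of the paper exploits. A buyer with value $v$ gains at most $v-r_i$ from each win, and she can secure $(v-b)H(b)$ by bidding just above $b$. She therefore wins with probability at least $\frac{v-b}{v-r_i}H(b)$. This bound remains valid when $v$ is lowered to the virtual value $w=D_i^-(t)$. Markov's inequality and \eqref{eq:psi} give $r_i\ge(1-t)w$, so the denominator $w-r_i$ is at most $tw$. The full proof is in Appendix~\ref{app:evaluation}.

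To choose $b$ in Theorem~\ref{thm:evaluation}, consider an outside buyer who has value $w$, faces no reserve, and wins all ties. Define her optimal utility, bid, and probability of winning by
\[
u(w)=\max_{0\le b\le w}(w-b)H(b),\qquad \beta(w)=\text{the largest maximizer},\qquad \chi(w)=H(\beta(w)).
\]
These functions have the usual properties of best responses.

\begin{lemma}\label{lem:best-response}
The functions $u$, $\beta$ and $\chi$ are well defined and non-decreasing on $[0,\infty)$, and $u(w)=\int_0^w\chi(s)\,ds$.
\end{lemma}

\section{Tight Guarantee for a Single Item}\label{sec:single}

In this section $K\equiv1$, except where noted. Then $H$ is the CDF of the highest bid $h=\max_ib_i$, and $\Rev=\E[h]$. Let $D=\prod_iD_i$ be the CDF of $\max_i\psi_i$, so that \eqref{eq:opt} reads $\OPT\le\int_0^1D^-(t)\,dt$. In Section~\ref{sec:merge}, we reduce the analysis to a bidding problem for one buyer with value distribution $D$. In Section~\ref{sec:ode}, we solve that problem. Section~\ref{sec:instance} presents the matching instance, and Section~\ref{sec:together} combines these steps.

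\subsection{Reduction to a Single Buyer}\label{sec:merge}

For a single item, part 1 of Theorem~\ref{thm:evaluation} extends to bids below the reserve. Indeed, the highest bid is below $r_i$ only if buyer $i$ abstains, and part 3 bounds the probability of this event by $t$ whenever $D_i^-(t)>0$. Consequently, buyer $i$ contributes at least $\int_0^1u(D_i^-(t))\,dt/t$ to revenue. Under the measure $dt/t$, the quantiles with virtual value above $w$ have mass $\ln(1/D_i(w))$. These masses add up to $\ln(1/D(w))$, so the $n$ buyers together count for exactly as much as one buyer with distribution $D$.

\begin{lemma}\label{lem:merge}
If $K\equiv1$, then every equilibrium satisfies $\displaystyle\Rev\ge\int_0^1u(D^-(t))\,\frac{dt}{t}$.
\end{lemma}

\subsection{An Equalizing Quantile-Based Strategy}\label{sec:ode}

We know nothing about $H$, so we bound $u$ from below with a strategy that does not depend on it. Suppose that the merged buyer bids $Q(t)$ at quantile $t$. In view of Lemma~\ref{lem:merge} and $\Rev=\E[h]$, we would like the weighted regret
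\[
\int_0^1D^-(t)\,dt\ -\ h\ -\ \int_0^1\big(D^-(t)-Q(t)\big)\one\{Q(t)\ge h\}\,\frac{dt}{t}
\]
to be at most zero in expectation over $h\sim H$. It suffices to control it for each deterministic $h$. Following \citet{km2025}, we ask that it be constant over the range of $Q$. Setting $h=Q(t)$ and differentiating in $t$ gives
\begin{equation}\label{eq:ode}
Q'(t)=\frac{D^-(t)-Q(t)}{t}.
\end{equation}
Their ODE has $1-D(Q(t))$ in the denominator. Ours is linear, and has the same form as the classical equation for symmetric equilibrium bids \citep{vickrey1961,rs1981}. To avoid the singularity at zero, we start it at a small quantile $\varepsilon$ and discard the lower quantiles.

\begin{lemma}\label{lem:ode}
For $\varepsilon\in(0,1)$, define $Q(t)=\frac1t\int_\varepsilon^tD^-(s)\,ds$ on $[\varepsilon,1]$. Then $0\le Q\le D^-$ on $[\varepsilon,1)$, the function $Q$ satisfies \eqref{eq:ode} almost everywhere, and for every $h\ge0$,
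\[
\int_\varepsilon^1\big(D^-(t)-Q(t)\big)\one\{Q(t)\ge h\}\,\frac{dt}{t}\ =\ \big(Q(1)-h\big)^+.
\]
\end{lemma}

The weighted regret of this strategy is therefore at most $\int_0^\varepsilon D^-(t)\,dt$ against every $h$, and this bound tends to zero with $\varepsilon$.

\subsection{A Matching Instance}\label{sec:instance}

In the worst case, a buyer with a heavy-tailed value shuts out a buyer with a nearly constant value by merely meeting her own reserve. The optimal auction collects almost the full monopoly revenue from both. We state the construction for any number of units, since we use it again in Section~\ref{sec:supply}.

\begin{proposition}\label{prop:instance}
Let $K\equiv k$ and $\varepsilon\in(0,1/2)$. Suppose that $k$ buyers have values uniform on $[1-\varepsilon,1]$, and $k$ buyers have the CDF $1-v^{-(1+\varepsilon)}$ on $[1,\infty)$. These distributions are regular, an equilibrium exists, and every equilibrium has $\Rev\le k$. In contrast, $\OPT\ge k\big(\varepsilon^\varepsilon+(1-\varepsilon)^2\big)$, which tends to $2k$ as $\varepsilon\to0$.
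\end{proposition}

\subsection{Putting It All Together}\label{sec:together}

Averaging the identity of Lemma~\ref{lem:ode} over $h\sim H$ and applying Lemma~\ref{lem:merge} gives $\Rev\ge Q(1)-\Rev$. As $\varepsilon\to0$, the top bid $Q(1)$ tends to the expectation of the largest virtual value. This yields our main result.

\begin{theorem}\label{thm:single}
Every equilibrium of the single-item first-price auction with monopoly reserves satisfies
\[
\Rev\ \ge\ \tfrac12\,\E\big[\max_i\psi_i\big]\ \ge\ \tfrac12\,\OPT.
\]
The revenue price of anarchy and the revenue price of stability both equal $2$. This remains true if only regular distributions are allowed.
\end{theorem}

The statement about stability shows that a seller who could select the equilibrium would not improve her worst case. Together with the result of \citet{hr2009}, the theorem also shows that first-price and second-price auctions with monopoly reserves have the same revenue guarantee, even though their revenues differ from one instance to another.

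\section{Impact of the Supply}\label{sec:supply}

We now return to a general log-concave supply $K$. Two features of the single-item argument are lost. Revenue is no longer determined by $H$, and the $K$-th highest bid can be below $r_i$ even when buyer $i$ never abstains. We address both issues by comparison with a Poisson market.

Let $\Pi_\lambda$ be a Poisson variable with mean $\lambda$, independent of $K$, and set $\pi(\lambda)=\Prob(\Pi_\lambda<K)$. The function $\pi$ decreases continuously and strictly from $1$ to $0$, and it is the derivative of $\lambda\mapsto\E[\min\{K,\Pi_\lambda\}]$. For $y\in[0,1]$, define
\[
\Phi(y)=\int_0^\infty\pi(\lambda)\,\one\{\pi(\lambda)>y\}\,d\lambda
\qquad\text{and}\qquad
\Gamma(y)=\int_0^\infty(\pi(\lambda)-y)^+\,d\lambda.
\]
Thus $\Phi(y)$ is the expected number of units sold in the Poisson market that leaves a unit over with probability $y$, and
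\[
\Gamma(y)=\sup_{\lambda\ge0}\big\{\E[\min\{K,\Pi_\lambda\}]-y\lambda\big\}.
\]
For $p\in[0,1]^n$, let $N_p$ be a sum of independent Bernoulli variables with means $p_i$, independent of $K$. Let $N_p^{-i}$ be the same sum without its $i$-th term.

\begin{lemma}\label{lem:comparison}
Fix $q\in[0,1]^n$, and let $y=\Prob(N_q<K)$ and $y_i=\Prob(N_q^{-i}<K)$.
\begin{enumerate}
\item Lower bound: $\E[\min\{K,N_q\}]\ge\Phi(y)$.
\item Upper bound: for every $p\in[0,1]^n$ and every set $L\subseteq\{i:p_i\le q_i\}$,
\[
\E[\min\{K,N_p\}]\ \le\ \Gamma(y)+\sum_{i\in L}\int_{1-p_i}^1\min\Big\{\frac yt,\,y_i\Big\}\,dt+\sum_{i\notin L}\int_{1-p_i}^1\frac yt\,dt.
\]
\end{enumerate}
\end{lemma}

In our application, $N_q$ counts the bids above $\beta(w)$, $N_p$ counts the virtual values above $w$, and $L$ consists of the buyers whose reserve exceeds $\beta(w)$. The terms $y/t$ and $y_i$ then correspond to parts 1 and 2 of Theorem~\ref{thm:evaluation}, and part 3 gives $p_i\le q_i$ on $L$.

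To prove the lemma, we start from a Poisson market and raise the Bernoulli probabilities gradually. At the same time, we remove Poisson mass at the rate that keeps the probability of a leftover unit equal to $y$. Log-concavity implies that this exchange increases both the number of units sold and each buyer's chance of finding a unit free. The first fact gives the lower bound, and the second gives the caps $y_i$ in the upper bound. Appendix~\ref{app:supply} has the details.

The lower bound will be integrated over bids, and the upper bound over virtual values. The next lemma connects the two. Its proof uses only that the outside buyer wins with probability at least $c$ by bidding the $c$-quantile of $H$.

\begin{lemma}\label{lem:conversion}
$\displaystyle\int_0^\infty\Gamma(\chi(w))\,dw\ \le\ \int_0^\infty\Phi(H(b))\,db$.
\end{lemma}

The winning bids therefore cover the term $\Gamma$ in the upper bound, and the winners' virtual values cover the remaining terms.

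\begin{theorem}\label{thm:multi}
For every log-concave supply $K$, every equilibrium of the pay-your-bid auction with monopoly reserves satisfies $\Rev\ge\frac12\OPT$. If $K\equiv k$ for any $k\ge1$, then the revenue price of anarchy and the revenue price of stability both equal $2$, even if only regular distributions are allowed.
\end{theorem}

In particular, a large supply does not improve the worst case. For position auctions with unequal weights, the theorem gives an upper bound of $2$, and we do not claim that it is attained for each choice of weights.

\section{Conclusion}

We have determined the revenue guarantee of first-price auctions with monopoly reserves: for any number of identical units, it is exactly one half of the optimum. For a single item, the proof turns the analysis of equilibria into a prior-independent bidding problem, in which the reserves give enough weight to low quantiles to eliminate regret. Our argument does not cover general matroid constraints or arbitrary position weights, where the factor $2$ remains open. The exact guarantees for the best anonymous reserve, and for jointly optimized personalized reserves, are also outside its scope.

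\appendix

\section{Proofs of Results in Section~\ref{sec:evaluation}}\label{app:evaluation}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:evaluation}}]
Fix a buyer $i$. Let $x(v)$ be her equilibrium probability of winning with value $v$, and define
\[
U(v)=\sup_{b\in\{0\}\cup[r_i,\infty)}(v-b)\,a_i(b),\qquad v\ge0.
\]

We first recall the payment identity. The function $U$ is convex, $1$-Lipschitz, and zero on $[0,r_i]$. If a bid $b$ attains the supremum at $v$, then $a_i(b)$ is a subgradient of $U$ at $v$. Hence $x(v)=U'(v)$ for almost every $v$ in the support of $F_i$. The point $r_i$ is not below the support, because the revenue curve is strictly increasing there. By Tonelli's theorem, the expected payment of buyer $i$ is
\begin{equation}\label{eq:payment}
\begin{aligned}
\E[v_ix(v_i)-U(v_i)]&=\E[v_ix(v_i)]-\int_{r_i}^\infty U'(v)(1-F_i(v))\,dv\\
&=\E[\varphi_i(v_i)x(v_i)]=\E[\psi_ix(v_i)].
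\end{aligned}
\end{equation}
Here we used that, almost everywhere, $x=0$ below $r_i$ and $\varphi_i\ge0$ above $r_i$.

Next, we bound $x$ from below. A bid $b'>\max\{b,r_i\}$ is admissible, and it wins whenever fewer than $K$ other bids exceed $b$, however ties are broken. Thus $a_i(b')\ge H_i(b)$. Moreover, every win costs at least $r_i$. Letting $b'$ decrease to $\max\{b,r_i\}$, we obtain for $F_i$-almost every $v>r_i$ and every $b\in[0,v)$ that
\begin{equation}\label{eq:sandwich}
(v-\max\{b,r_i\})\,H_i(b)\ \le\ U(v)\ \le\ (v-r_i)\,x(v).
\end{equation}
For $w,b\ge0$, define
\[
\rho(w,b)=\begin{cases}1&\text{if }b<r_i,\\ \dfrac{w-b}{w-r_i}&\text{if }r_i\le b<w,\\ 0&\text{otherwise,}\end{cases}
\qquad\text{and}\qquad Y(w)=\sup_{b\ge0}\rho(w,b)H_i(b).
\]
For each $b$, the function $\rho(\cdot,b)$ is non-decreasing with values in $[0,1]$, and hence so is $Y$. By \eqref{eq:sandwich} and \eqref{eq:psi}, we have $x(v_i)\ge Y(v_i)\ge Y(\psi_i)$ almost surely on $\{v_i>r_i\}$, while $\psi_i=0$ almost surely on the complement. Set $X_i(t)=Y(D_i^-(t))$. Then
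\[
\E[\psi_ix(v_i)]\ \ge\ \E[\psi_iY(\psi_i)]\ =\ \int_0^1D_i^-(t)X_i(t)\,dt.
\]
Summing over buyers and using \eqref{eq:payment} proves \eqref{eq:evaluation}.

For part 1, let $w=D_i^-(t)$. There is nothing to prove if $b\ge w$, so assume that $r_i\le b<w$. Since $D_i^-$ is non-decreasing, \eqref{eq:psi} gives
\[
(1-t)w\le\int_t^1D_i^-(s)\,ds\le\E[\psi_i]\le r_i.
\]
Therefore $0<w-r_i\le tw$, and
\[
wX_i(t)\ \ge\ w\cdot\frac{w-b}{w-r_i}\,H_i(b)\ \ge\ \frac{(w-b)H(b)}{t}.
\]

Part 2 holds because $\rho(w,b)=1$ for $b<r_i$.

For part 3, we have $H_i(b)\ge H(b)>0$. By \eqref{eq:sandwich}, almost every type $v>r_i$ has positive utility. Such a type does not abstain, and so bids at least $r_i>b$. Hence $\Prob(b_i\le b)\le F_i(r_i)\le D_i(0)$, where the last step uses \eqref{eq:psi}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:best-response}}]
Since $H$ is non-decreasing and right-continuous, $b\mapsto(w-b)H(b)$ is upper semi-continuous on $[0,w]$. Its maximizers form a non-empty compact set, so $\beta(w)$ exists. We have $u\ge0$, and bids above the value yield at most zero. Hence, for all $w,w'\ge0$,
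\[
u(w')\ \ge\ (w'-\beta(w))\chi(w)\ =\ u(w)+(w'-w)\chi(w).
\]
For $w<w'$, this inequality and its mirror image give
\[
\chi(w)\le\frac{u(w')-u(w)}{w'-w}\le\chi(w').
\]
It follows that $\chi$ is non-decreasing. As $u(0)=0$, it also follows that $u(w)=\int_0^w\chi(s)\,ds$.

Finally, suppose that $w<w'$ and $\beta(w')<\beta(w)$. Then $\chi(w')\le\chi(w)$, so the two are equal. If their common value is positive, then the bid $\beta(w')$ is strictly better than $\beta(w)$ for the value $w$, which is impossible. If it is zero, then $u(w')=0$, and so $\beta(w')=w'>\beta(w)$, which is again a contradiction.
\end{proof}

\section{Proofs of Results in Section~\ref{sec:single}}\label{app:single}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:merge}}]
Fix $i$ and $t\in(0,1)$, and let $w=D_i^-(t)$ and $b=\beta(w)$. We claim that $wX_i(t)\ge u(w)/t$. We may assume that $u(w)>0$, so that $w>0$ and $H(b)>0$. If $b\ge r_i$, the claim is part 1 of Theorem~\ref{thm:evaluation}. If $b<r_i$, then the independence of the bids and parts 2 and 3 give
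\[
H(b)=\Prob(b_i\le b)\,H_i(b)\le D_i(0)X_i(t)\le tX_i(t),
\]
where the last step holds because $w>0$ implies $t>D_i(0)$. Thus $u(w)\le wH(b)\le twX_i(t)$, as claimed. By \eqref{eq:evaluation},
\[
\Rev\ge\sum_{i=1}^n\int_0^1u(D_i^-(t))\,\frac{dt}{t}.
\]
For any CDF $C$ on $[0,\infty)$, Lemma~\ref{lem:best-response} and Tonelli's theorem yield
\[
\int_0^1u(C^-(t))\,\frac{dt}t=\int_0^\infty\chi(w)\int_0^1\one\{t>C(w)\}\,\frac{dt}{t}\,dw=\int_0^\infty\chi(w)\ln\frac1{C(w)}\,dw.
\]
We apply this identity to each $D_i$ and to $D$. Since $\sum_i\ln(1/D_i)=\ln(1/D)$ in $[0,\infty]$, the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:ode}}]
The function $D^-$ is integrable by \eqref{eq:psi}, so $Q$ is absolutely continuous on $[\varepsilon,1]$. As $D^-$ is non-negative and non-decreasing, $0\le Q(t)\le\frac{t-\varepsilon}{t}D^-(t)$. Differentiating $tQ(t)=\int_\varepsilon^tD^-(s)\,ds$ gives \eqref{eq:ode} almost everywhere. In particular, $Q$ is non-decreasing, and the integral in the statement equals $\int_\varepsilon^1Q'(t)\one\{Q(t)\ge h\}\,dt$. This is zero if $h>Q(1)$. Otherwise, since $Q$ is continuous and $Q(\varepsilon)=0$, the set $\{Q\ge h\}$ is an interval $[t_h,1]$ with $Q(t_h)=h$. The integral then equals $Q(1)-h$.
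\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:instance}}]
Call the first $k$ buyers weak and the others strong. A weak buyer has virtual value $2v-1$, and a strong buyer has virtual value $\varepsilon v/(1+\varepsilon)$. Both are positive and increasing on the respective supports. The distributions are therefore regular, and the monopoly reserves are $1-\varepsilon$ and $1$.

Suppose that every buyer bids her reserve. Each strong buyer wins for sure at the lowest price available to her. A weak buyer can win only by bidding at least $1$, which is not profitable. This profile is thus an equilibrium.

Now consider any equilibrium, and let $A$ be the event that fewer than $k$ bids are at least $1$. If $\Prob(A)>0$, then each strong buyer would win with positive probability by bidding $1$, so she almost surely does not abstain. But then at least $k$ bids are at least $1$ almost surely, a contradiction. Hence $\Prob(A)=0$, and equilibrium bids below $1$ almost surely lose. A weak buyer almost surely has a value below $1$, so she uses a bid of at least $1$ only if that bid wins with probability zero. It follows that weak buyers pay nothing. By \eqref{eq:payment} and \eqref{eq:psi}, each strong buyer pays at most $1$ in expectation. Therefore $\Rev\le k$.

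To bound $\OPT$, assign one unit and one weak buyer to each strong buyer. Offer the unit to the strong buyer at the price $1/\varepsilon$ and, if she declines, to the weak buyer at the price $1-\varepsilon$. Each unit earns $\varepsilon^\varepsilon+(1-\varepsilon^{1+\varepsilon})(1-\varepsilon)\ge\varepsilon^\varepsilon+(1-\varepsilon)^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:single}}]
Fix $\varepsilon\in(0,1)$, and let $Q$ be as in Lemma~\ref{lem:ode}. By Lemma~\ref{lem:merge}, the definition of $u$, and Lemma~\ref{lem:ode} with Tonelli's theorem,
\begin{align*}
\Rev&\ge\int_\varepsilon^1\big(D^-(t)-Q(t)\big)H(Q(t))\,\frac{dt}t\\
&=\E_{h\sim H}\big[(Q(1)-h)^+\big]\ \ge\ \int_\varepsilon^1D^-(t)\,dt-\Rev.
\end{align*}
Letting $\varepsilon\to0$ gives $2\,\Rev\ge\E[\max_i\psi_i]$, and the right-hand side is at least $\OPT$ by \eqref{eq:opt}. So the price of anarchy is at most $2$. By Proposition~\ref{prop:instance} with $k=1$, the price of stability is at least $2$, already for regular distributions. Since it never exceeds the price of anarchy, both equal $2$.
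\end{proof}

\section{Proofs of Results in Section~\ref{sec:supply}}\label{app:supply}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:comparison}}]
If $y=0$, then $N_q\ge K$ almost surely and $\Phi(0)=\Gamma(0)=\E[K]$, so both parts hold. If $y=1$, then $\Phi(1)=\Gamma(1)=0$ and every $y_i=1$. Part 1 is then trivial, and part 2 follows from $\E[\min\{K,N_p\}]\le\sum_ip_i$. From now on, assume that $0<y<1$.

\emph{Step 1: the interpolation.} For $p\in[0,1]^n$ and $\lambda\ge0$, let $B_i$ be Bernoulli with mean $p_i$, and let $K,B_1,\dots,B_n,\Pi_\lambda$ be independent. For $i\ne j$, define
\[
Z=K-\sum_lB_l-\Pi_\lambda,\qquad Z_i=Z+B_i,\qquad Z_{ij}=Z+B_i+B_j.
\]
Bernoulli and Poisson variables are log-concave, and so are their negatives. A sum of independent log-concave integer-valued variables is log-concave \citep{kg1971}. Hence $Z$, $Z_i$ and $Z_{ij}$ are all log-concave. Let
\[
G(p,\lambda)=\E\Big[\min\Big\{K,\sum_lB_l+\Pi_\lambda\Big\}\Big]=\E[K]-\E[Z^+].
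\]
This function and the probabilities below are affine in each $p_i$ and entire in $\lambda$. Differentiating the Bernoulli and Poisson probabilities gives
\begin{equation}\label{eq:derivatives}
\begin{aligned}
\partial_\lambda G&=\Prob(Z\ge1),&\qquad\partial_{p_j}G&=\Prob(Z_j\ge1),\\
\partial_\lambda\Prob(Z\ge1)&=-\Prob(Z=1),&\partial_{p_j}\Prob(Z\ge1)&=-\Prob(Z_j=1),\\
\partial_\lambda\Prob(Z_i\ge1)&=-\Prob(Z_i=1),&\partial_{p_j}\Prob(Z_i\ge1)&=-\Prob(Z_{ij}=1)\quad(j\ne i).
\end{aligned}
\end{equation}
For fixed $p$, the probability $\Prob(Z\ge1)$ tends to zero as $\lambda\to\infty$, and it is strictly decreasing in $\lambda$ unless it is identically zero. Let $\lambda(p)$ be the smallest $\lambda\ge0$ at which it is at most $y$. Let $\xi_i(p)$ be the value of $\Prob(Z_i\ge1)$ at $(p,\lambda(p))$.

Consider the box $\mathcal{B}=\{p:0\le p\le q\}$. For $p\in\mathcal B$ we have $\Prob(N_p<K)\ge y$, so $\lambda(p)$ is the unique non-negative solution of $\Prob(Z\ge1)=y$. In particular, $\lambda(q)=0$ and $\pi(\lambda(0))=y$. Being the unique solution and bounded by $\lambda(0)$, it is continuous in $p$. At this solution, the support of $Z$ is an interval that contains a positive and a non-positive integer, so $\Prob(Z=1)>0$. By the implicit function theorem, $\lambda(\cdot)$ is continuously differentiable on $\mathcal B$, with
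\begin{equation}\label{eq:exchange}
\partial_{p_j}\lambda(p)=-\frac{\Prob(Z_j=1)}{\Prob(Z=1)}\le0.
\end{equation}
In Steps 2 and 3, all probabilities are evaluated at $(p,\lambda(p))$ with $p\in\mathcal B$.

\emph{Step 2: proof of part 1.} Fix $j$, and write $z_l=\Prob(Z_j=l)$. Since $Z=Z_j-B_j$ with $B_j$ independent of $Z_j$, we have $\Prob(Z=l)=(1-p_j)z_l+p_jz_{l+1}$. By \eqref{eq:derivatives} and \eqref{eq:exchange},
\begin{align*}
\Prob(Z=1)\cdot\frac{d}{dp_j}G(p,\lambda(p))
&=\Prob(Z_j\ge1)\Prob(Z=1)-\Prob(Z\ge1)\Prob(Z_j=1)\\
&=p_j\sum_{l\ge1}(z_lz_2-z_{l+1}z_1).
\end{align*}
Each summand is non-negative by log-concavity. Hence $G(p,\lambda(p))$ is non-decreasing in every coordinate on $\mathcal B$, and
\[
\E[\min\{K,N_q\}]=G(q,0)\ge G(0,\lambda(0))=\int_0^{\lambda(0)}\pi(\lambda)\,d\lambda=\Phi(y).
\]

\emph{Step 3: $\xi_i\le y_i$ on $\mathcal B$.} Since $\xi_i(q)=y_i$, it suffices to show that $\xi_i$ is non-decreasing in every coordinate on $\mathcal B$. It depends on $p_i$ only through $\lambda(p)$, so it is non-decreasing in $p_i$ by \eqref{eq:derivatives} and \eqref{eq:exchange}. For $j\ne i$, now write $z_l=\Prob(Z_{ij}=l)$. Then
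\begin{align*}
\Prob(Z_i=1)&=(1-p_j)z_1+p_jz_2,\\
\Prob(Z_j=1)&=(1-p_i)z_1+p_iz_2,\\
\Prob(Z=1)&=(1-p_i)(1-p_j)z_1+\big(p_i(1-p_j)+p_j(1-p_i)\big)z_2+p_ip_jz_3.
\end{align*}
Using \eqref{eq:derivatives}, \eqref{eq:exchange} and log-concavity, we get
\begin{align*}
\Prob(Z=1)\cdot\partial_{p_j}\xi_i(p)&=\Prob(Z_i=1)\Prob(Z_j=1)-z_1\Prob(Z=1)\\
&=p_ip_j(z_2^2-z_1z_3)\ \ge\ 0.
\end{align*}

\emph{Step 4: proof of part 2.} For every $p\in[0,1]^n$, define
\[
W(p)=\max_{\lambda\ge0}\{G(p,\lambda)-y\lambda\}.
\]
By \eqref{eq:derivatives}, the objective is concave in $\lambda$ and is maximized at $\lambda(p)$. We have $W(0)=\Gamma(y)$ and $W(p)\ge G(p,0)=\E[\min\{K,N_p\}]$. As a function of $p_i$ alone, $W$ is a maximum of affine functions with slopes in $[0,1]$, and the one indexed by $\lambda(p)$ has slope $\xi_i(p)$. Thus $W$ is convex and Lipschitz in $p_i$, with subgradient $\xi_i(p)$. Its increments along coordinate $i$ are therefore integrals of $\xi_i$. Moreover, at $(p,\lambda(p))$,
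\[
y\ \ge\ \Prob(Z\ge1)\ \ge\ \Prob(B_i=0)\,\Prob(Z_i\ge1)\ =\ (1-p_i)\,\xi_i(p).
\]

Now move from $0$ to the given vector $p$, raising one coordinate at a time and starting with the coordinates in $L$. While coordinate $i$ is being raised and has value $s<1$, the last display gives $\xi_i\le y/(1-s)$. If $i\in L$, the path is still inside $\mathcal B$, so Step 3 also gives $\xi_i\le y_i$. Therefore
\[
W(p)\le\Gamma(y)+\sum_{i\in L}\int_0^{p_i}\min\Big\{\frac y{1-s},\,y_i\Big\}\,ds+\sum_{i\notin L}\int_0^{p_i}\frac y{1-s}\,ds.
\]
Substituting $t=1-s$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:conversion}}]
Fix $c\in(0,1)$. Since $H(H^-(c))\ge c$ and $u\ge0$, we have $u(w)\ge c\,(w-H^-(c))$ for every $w\ge0$. By Lemma~\ref{lem:best-response}, $\chi$ is non-decreasing and integrates to $u$. Hence
\[
\int_0^\infty(c-\chi(w))^+\,dw=\sup_{w\ge0}\{cw-u(w)\}\le c\,H^-(c)=\int_0^\infty c\,\one\{c>H(b)\}\,db.
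\]
Take $c=\pi(\lambda)$, integrate over $\lambda\in(0,\infty)$, and apply Tonelli's theorem on both sides.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:multi}}]
Fix an equilibrium. The bids are independent, so for each $b\ge0$ we may apply part 1 of Lemma~\ref{lem:comparison} with $q_i=\Prob(b_i>b)$ and $y=H(b)$. Together with \eqref{eq:rev} and Lemma~\ref{lem:conversion}, this gives
\begin{equation}\label{eq:first-half}
\Rev\ \ge\ \int_0^\infty\Phi(H(b))\,db\ \ge\ \int_0^\infty\Gamma(\chi(w))\,dw.
\end{equation}

For $w\ge0$ and $t\in(0,1)$, define
\[
c_i(w,t)=\begin{cases}\min\{\chi(w)/t,\ H_i(\beta(w))\}&\text{if }\beta(w)<r_i,\\ \chi(w)/t&\text{if }\beta(w)\ge r_i.\end{cases}
\]
We claim that, for every $w\ge0$,
\begin{equation}\label{eq:layer}
\E\big[\min\{K,\#\{i:\psi_i>w\}\}\big]\ \le\ \Gamma(\chi(w))+\sum_{i=1}^n\int_{D_i(w)}^1c_i(w,t)\,dt.
\end{equation}
If $\chi(w)=0$, this holds because $\Gamma(0)=\E[K]$. Otherwise, set
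\[
p_i=1-D_i(w),\qquad q_i=\Prob(b_i>\beta(w)),\qquad L=\{i:\beta(w)<r_i\}.
\]
In the notation of Lemma~\ref{lem:comparison}, $y=\chi(w)$ and $y_i=H_i(\beta(w))$. For $i\in L$, part 3 of Theorem~\ref{thm:evaluation} gives $1-q_i\le D_i(0)\le D_i(w)$, that is, $p_i\le q_i$. So \eqref{eq:layer} is part 2 of Lemma~\ref{lem:comparison}.

Integrating \eqref{eq:layer} over $w$, and using \eqref{eq:opt}, \eqref{eq:first-half} and Tonelli's theorem, we obtain
\begin{equation}\label{eq:almost}
\OPT\ \le\ \Rev+\sum_{i=1}^n\int_0^1\int_0^{D_i^-(t)}c_i(w,t)\,dw\,dt.
\end{equation}
Fix $i$ and $t$, and write $\bar w=D_i^-(t)$. We show that the inner integral is at most $\bar wX_i(t)$.
\begin{itemize}
\item Suppose that $\beta(\bar w)\ge r_i$. As $c_i(w,t)\le\chi(w)/t$, Lemma~\ref{lem:best-response} bounds the inner integral by $u(\bar w)/t$. This is at most $\bar wX_i(t)$, by part 1 of Theorem~\ref{thm:evaluation} with $b=\beta(\bar w)$.
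\item Suppose that $\beta(\bar w)<r_i$. Since $\beta$ is non-decreasing, $\beta(w)<r_i$ for all $w\le\bar w$. Part 2 of Theorem~\ref{thm:evaluation} then gives $c_i(w,t)\le H_i(\beta(w))\le X_i(t)$ for all such $w$.
\end{itemize}
By \eqref{eq:evaluation}, the sum in \eqref{eq:almost} is therefore at most $\Rev$, and $\OPT\le2\,\Rev$. For $K\equiv k$, Proposition~\ref{prop:instance} shows that the price of stability is at least $2$, already for regular distributions. Hence it and the price of anarchy both equal $2$.
\end{proof}

\end{document}
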